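\documentclass[a4paper,10pt]{article}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{cor}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\PP}{\mathbb{P}}
\newcommand{\calO}{\mathcal{O}}
\newcommand{\calI}{\mathcal{I}}
\newcommand{\calE}{\mathcal{E}}
\newcommand{\irr}{\operatorname{irr}}
\newcommand{\cg}{\operatorname{cov.gon}}
\newcommand{\step}[1]{\medskip\noindent{\bf Step #1}:}

\begin{document}
\title{The canonical class and the irrationality\\ of smooth surfaces in $\PP^4$}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Smooth surfaces in $\PP^4$ which are not of general type have bounded degree, by a theorem of Ellingsrud and Peskine. We show that the canonical class in fact grows with the degree. If $X\subset\PP^{n+2}$ is smooth of dimension $n\ge2$ and degree $d$, then $K-tH$ is big for all $t<\frac17d^{1/3}-n-2$. It follows that $X$ is not covered by curves of gonality at most $\frac1{14}d^{1/3}-\frac n2$, so that the rational surfaces can be replaced, in the finiteness conjecture of Hartshorne and Lichtenbaum, by the surfaces of any given degree of irrationality. We also obtain an explicit degree bound for threefolds in $\PP^5$ not of general type. Two further applications concern surfaces: every pencil has degree at least $\frac d2-2d^{2/3}$, where the factor $\frac12$ is sharp, and a non-normal hypersurface in $\PP^4$ contains only finitely many families of smooth surfaces.
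\end{abstract}

\section{Introduction}\label{sectionI}

The classification of smooth rational surfaces in $\PP^4$ (see \cite{CH}, \cite{DS} and the references there) is a finite problem. This was conjectured by Hartshorne and Lichtenbaum, and proved by Ellingsrud and Peskine \cite{EP} for all surfaces not of general type. Braun and Fl{\o}ystad \cite{BF} bounded the degree of these surfaces by $105$, and Decker and Schreyer \cite{DS} by $52$. Finiteness for threefolds in $\PP^5$ is due to Braun, Ottaviani, Schneider and Schreyer \cite{BOSS}.

A surface of general type can still be very close to a rational one: it may be a double plane, or carry a pencil of hyperelliptic curves. The usual measures for this are the {\em degree of irrationality} $\irr(X)$, the least degree of a dominant rational map $X\dashrightarrow\PP^n$, and the {\em covering gonality} $\cg(X)$, the least gonality of the curves in a family covering $X$. One has $\irr(X)\ge\cg(X)$. Both grow with the degree for smooth hypersurfaces \cite{BCD}, \cite{BDELU}, for general complete intersections \cite{CCZ} and for sufficiently positive divisors in a fixed variety \cite{LSU}. These results use the adjunction formula, which is not available for an arbitrary surface in $\PP^4$. Our aim is to find a substitute for it.

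We work over $\mathbb{C}$. For a smooth irreducible projective variety $X$ with hyperplane class $H$ and canonical class $K$ we set
$$
\tau(X)=\sup\{t\in\mathbb{R};\ K-tH\text{ is big}\}.
$$
Thus $X$ is of general type if and only if $\tau(X)>0$.

\begin{theorem}\label{main}
Let $X\subset\PP^{n+2}$ be a smooth irreducible variety of dimension $n\ge2$ and degree $d$. Then
$$
\tau(X)\ \ge\ \tfrac17\,d^{1/3}-n-2
\qquad\text{and}\qquad
\irr(X)\ \ge\ \cg(X)\ >\ \tfrac1{14}\,d^{1/3}-\tfrac n2 .
$$
\end{theorem}

\begin{cor}\label{cormain}
{\rm(i)} For each $k$, the smooth surfaces in $\PP^4$ which are covered by curves of gonality $\le k$ have degree $<14^3(k+1)^3$. In particular they form finitely many families. The same holds for the surfaces with degree of irrationality $\le k$.

\noindent{\rm(ii)} A smooth threefold in $\PP^5$ which is not of general type has degree at most $35^3$.
\end{cor}

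The case $k=1$ of (i) contains the conjecture of Hartshorne and Lichtenbaum. We do not know of an earlier proof for any $k\ge2$, nor of an earlier explicit bound in (ii). No such statement holds for curves in $\PP^3$.

Section~\ref{sectionII} treats surfaces. Let $s$ be the least degree of a hypersurface containing the surface. We play two estimates against each other. Positivity of the normal bundle gives a bound for $\tau$ which is good when $s$ is large. When $s$ is small we show that $K$ is numerically close to a multiple of $H$. The genus inequalities used here are those of \cite[Lemme 1]{EP}, and the method of bounding $\chi(\calO)$ by the Hilbert function of a plane section also goes back to \cite{EP} and \cite{BF}. We include proofs, since we need both with uniform control in $s$. Section~\ref{sectionIII} carries the argument over to threefolds. It uses ideas from \cite{BOSS} and an inequality of the kind found by Ellia, Franco and Gruson \cite{EFG}.

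In section~\ref{sectionIV} we complete the proof of Theorem~(\ref{main}) and then turn to pencils, such as the pencil residual to a plane curve on which the method of Catanese and Hulek \cite{CH} is based. Ellia \cite{E} bounded the degree of rational surfaces ruled in cubics or quartics, by arguments which he noted do not seem to generalize. We show that every pencil on every smooth surface in $\PP^4$ has degree at least $\frac d2-2d^{2/3}$ (Theorem~(\ref{pencil})). In section~\ref{sectionV} we prove that a smooth surface on a non-normal hypersurface of degree $s$ has degree at most $12s^7$ (Theorem~(\ref{nonnormal})). Ellia and Folegatti \cite{EF} had obtained boundedness for regular surfaces on hypersurfaces with an $(s-2)$-fold plane, and expected the regularity assumption to be superfluous.

Our results do not improve the degree bound for rational surfaces, and we do not claim that the exponent $\frac13$ is optimal. What remains open is discussed in section~\ref{sectionVI}.

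\section{The canonical class of a surface in $\PP^4$}\label{sectionII}

We first fix some notation, valid for any smooth irreducible $X\subset\PP^{n+2}$ of dimension $n\ge2$ and degree $d$. If $N$ is the normal bundle, then $N(-1)$ is generated by the vector fields $\partial/\partial x_i$. Hence
$$
L:=c_1(N(-1))=K+(n+1)H
$$
is base point free, and $\tau(X)\ge-n-1$. We write $\lambda=L.H^{n-1}/d$. The self-intersection formula $c_2(N)=dH^2$ gives
\begin{equation}\label{c2}
c_2(N(-1))=(d-1)H^2-L.H .
\end{equation}
For a globally generated bundle of rank $2$, the classes
\begin{equation}\label{pos}
c_2,\qquad c_1^2-c_2,\qquad c_1^3-2c_1c_2
\end{equation}
have non-negative degree on all subvarieties of the appropriate dimension \cite[Example 12.1.7]{F}.

Let $V$ be a hypersurface of least degree $s$ containing $X$. It is integral. It is not singular along $X$, since the partial derivatives of its equation have smaller degree. We have
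\begin{equation}\label{sbound}
s\le d,\qquad s^2\le(n+1)(n+2)\,d .
\end{equation}
The first inequality follows by taking a cone over $X$. For the second, restriction to hyperplane sections gives $h^0(\calO_X(k))\le d\binom{k+n}{n}$, and for $k=s-1$ this number is at least $\binom{k+n+2}{n+2}$. In this section we prove

\begin{theorem}\label{surface}
Let $S\subset\PP^4$ be a smooth surface of degree $d$, and let $s$ be the least degree of a hypersurface containing it. Then

\noindent{\rm(i)} $\tau(S)\le\frac ds+s-5$,

\noindent{\rm(ii)} $\tau(S)\ge\frac{sd}{2(d+s^2)}-\frac72$,

\noindent{\rm(iii)} $\tau(S)\ge\frac ds-\sqrt{7sd}-\frac72$ if $s^2\le d$,

\noindent{\rm(iv)} $\tau(S)\ge\frac17d^{1/3}-4$.
\end{theorem}

Complete intersections give equality in (i).

On a smooth surface with a nef and big class $H$ we put $\|\alpha\|^2=(\alpha.H)^2/H^2-\alpha^2$. By the Hodge index theorem this defines a seminorm with $\|H\|=0$, and
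\begin{equation}\label{hodge}
\left|\alpha.\beta-\frac{(\alpha.H)(\beta.H)}{H^2}\right|\le\|\alpha\|\,\|\beta\|,
\qquad
\|\alpha\|\le\frac{\alpha.H}{\sqrt{H^2}}\quad\text{for $\alpha$ nef.}
\end{equation}

\begin{lemma}\label{rank2}
Let $\calE$ be a globally generated bundle of rank $2$ on a smooth projective surface, and let $\calE\to\calO(M)$ be a non-zero map. Let $D$ be the divisorial part of its zero scheme. Then $P=M-D$ is nef, and $c_2(\calE)\le c_1(\calE).P$.
\end{lemma}

\begin{proof}
The image is $\calI_Z(P)$ with $Z$ finite, and the kernel is a line bundle. Hence $c_2(\calE)=(c_1(\calE)-P).P+\deg Z$. Since $\calI_Z(P)$ is globally generated, $P$ is nef and $\deg Z\le P^2$.
\end{proof}

In the next three statements $V=\{F=0\}$ may be any integral hypersurface which contains $S$ and is not singular along $S$, and $s$ denotes its degree. The differential of $F$ defines a non-zero map $N(-1)\to\calO_S(s-1)$. Its zero scheme is cut out by the ideal $J$ of partial derivatives of $F$, and we denote the divisorial part by $D$.

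Let $C\subset Y$ be the sections of $S\subset V$ by a general hyperplane, and let $\pi$ be the genus of $C$. Then
$$
2\pi-2=(\lambda-2)d .
$$
The surface $Y$ is integral, and it is smooth at the general point of $C$. Let $\tilde Y$ be its minimal resolution. As $C$ is smooth, it is isomorphic to its strict transform $\tilde C\subset\tilde Y$.

\begin{proposition}[cf.\ \cite{EP}]\label{genus}
We have
$$
\frac{d-1}{s}\le\lambda\le\frac ds+s-2,\qquad L.D\le(s-1)^2d,\qquad \|\tilde C\|^2\le\frac{(s-1)^2d}{s}.
$$
\end{proposition}

\begin{proof}
By (\ref{c2}) and Lemma~(\ref{rank2}), $d(d-1-\lambda)\le(s-1)\lambda d-L.D$. Since $L$ is nef this gives
\begin{equation}\label{LD}
0\le L.D\le d(s\lambda+1-d),
\end{equation}
and hence the lower bound for $\lambda$.

Write $K_{\tilde Y}=(s-4)H-E$ with $E$ supported over the singular locus of $Y$. The push-forward of $E$ to the normalization of $Y$ is the conductor, and $-E$ is nef on the exceptional curves because the resolution is minimal. So $E$ is effective by the negativity lemma. Since $\tilde C$ is not a component of $E$, adjunction gives
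$$
(\lambda-2)d\le\tilde C^2+(s-4)d=\frac{d^2}{s}-\|\tilde C\|^2+(s-4)d .
$$
This proves the upper bound for $\lambda$. Inserting the two bounds for $\lambda$ into (\ref{LD}) and into the last inequality we obtain the remaining claims.
\end{proof}

Assume now that $2\le s\le\sqrt d$, and set $a=d/s$. Then $s\le a$, and $\lambda\le a+s-2\le d/2$. For $j\ge1$ let
$$
w_j=\max(d-sj,0),\qquad
\varepsilon_j=\begin{cases}\binom{s-1}{2}&\text{if }j\le2a\\ 0&\text{if }j>2a.\end{cases}
$$
Comparison with integrals shows that
\begin{gather}
\sum_j w_j\le\frac{d^2}{2s},\qquad
\frac{d^3}{6s^2}-\frac{d^2}{s}\le\sum_j(j-1)w_j\le\frac{d^3}{6s^2},\label{sumw}\\
\sum_j\varepsilon_j\le\Big(s-3+\frac2s\Big)d,\qquad \sum_j(j-1)\varepsilon_j\le d^2 .\label{sume}
\end{gather}
For instance $\sum(j-1)w_j$ lies between $\int_2^a(x-2)(d-sx)\,dx=s(a-2)^3/6$ and $\int_0^ax(d-sx)\,dx$.

Let $\Gamma$ be a general plane section of $S$. We denote Hilbert functions by $h_S$, $h_C$, $h_\Gamma$.

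\begin{lemma}\label{points}
If $2\le s\le\sqrt d$, then $d-h_\Gamma(j)\le w_j+\varepsilon_j$ for all $j\ge1$.
\end{lemma}

\begin{proof}
The plane cuts $V$ in an integral curve $B$ of arithmetic genus $p=\binom{s-1}{2}$, and $\Gamma$ lies in the smooth locus of $B$. All sections of $\calO_B(j)$ come from forms, so $d-h_\Gamma(j)\le h^1(\calO_B(j)(-\Gamma))$. This line bundle has degree $m=sj-d$. By Riemann-Roch its $h^1$ equals $p-1-m$ if $m<0$, and is at most $p$ if $m\ge0$. If $j>2a$, then $m>s^2>2p-2$ and $h^1$ vanishes.
\end{proof}

The double point formula $d^2-10d-5H.K-2K^2+12\chi(\calO_S)=0$ can be written as
\begin{equation}\label{dp}
L^2=6\chi(\calO_S)+\tfrac12\,d\,(d+7\lambda-13).
\end{equation}

\begin{proposition}\label{close}
If $2\le s\le\sqrt d$, then $\|L\|^2\le7sd^2$.
\end{proposition}

\begin{proof}
Let $e(k)=h_C(k)-(kd+1-\pi)$. By Castelnuovo's theorem (see \cite{GLP}) we have $H^1(\calI_C(k))=H^1(\calO_C(k))=0$ for $k\ge d-2$, so $e(k)=0$ in this range. We proceed in three steps.

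\step{1} $\chi(\calO_S)\ge\sum_{k=1}^{d-3}e(k)$.

Indeed $h_S(k)-h_S(k-1)\ge h_C(k)$, and therefore for $m\gg0$
$$
\chi(\calO_S)=h_S(m)-\sum_{k=1}^m(kd+1-\pi)\ge1+\sum_{k=1}^me(k).
$$

\step{2} $e(k)\ge\sum_{j>k}w_j-(s-\frac34)d$.

We have $e(0)=\pi$ and $e(k)-e(k-1)\ge h_\Gamma(k)-d$. So $e(k)\ge\pi-\sum_{j\le k}(w_j+\varepsilon_j)$ by Lemma~(\ref{points}). Proposition~(\ref{genus}) gives $\pi\ge\frac{d^2}{2s}-\frac d{2s}-d$. Using (\ref{sumw}) and (\ref{sume}) we find
$$
e(k)\ge\sum_{j>k}w_j-\Big(s-2+\frac5{2s}\Big)d,
$$
and the claim follows since $s\ge2$.

\step{3} Conclusion.

If $w_j\ne0$, then $j-1\le d-3$. Hence Steps 1 and 2 and (\ref{sumw}) yield
$$
\chi(\calO_S)\ge\sum_j(j-1)w_j-\Big(s-\frac34\Big)d^2\ge\frac{d^3}{6s^2}-\Big(s-\frac14\Big)d^2 .
$$
Since $d\ge4$ and $\lambda\ge\frac32$, the last term in (\ref{dp}) is positive. Thus $L^2\ge a^2d-(6s-\frac32)d^2$. On the other hand $\lambda^2d\le(a+s)^2d\le a^2d+3d^2$. Together this gives $\|L\|^2=\lambda^2d-L^2\le(6s+\frac32)d^2\le7sd^2$.
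\end{proof}

\begin{proof}[Proof of Theorem~(\ref{surface})]
If $s=1$, then $\tau(S)=d-4$ and all claims are clear. Let $s\ge2$. A big class has positive degree, so $\tau(S)\le\lambda-3$, and (i) follows from Proposition~(\ref{genus}).

For $t<\lambda-\|L\|/\sqrt d$ the class $L-tH$ has positive square and positive degree, and is therefore big. Hence
\begin{equation}\label{tau}
\tau(S)+3\ \ge\ \lambda-\frac{\|L\|}{\sqrt d}\ =\ \lambda-\sqrt{\lambda^2-L^2/d}\ \ge\ \frac{L^2}{2\lambda d}.
\end{equation}
The first of these inequalities gives (iii), by Propositions~(\ref{genus}) and (\ref{close}).

By (\ref{c2}) and (\ref{pos}) we have $L^2\ge d(d-1-\lambda)$, so (\ref{tau}) also gives $\tau(S)+\frac72\ge\frac{d-1}{2\lambda}$. Since $\frac ds+s\le2d$,
\begin{equation}\label{ratio}
\frac{d-1}{\lambda}\ge\frac{d-1}{\frac ds+s-2}\ge\frac{d}{\frac ds+s}=\frac{sd}{d+s^2},
\end{equation}
and this proves (ii).

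For (iv) put $u=d^{1/3}$. Since $\tau(S)\ge-3$ we may assume $u\ge2$. If $s\le u/2$, then (iii) gives $\tau(S)+\frac72\ge(2-\sqrt{7/2})u^2\ge u/7$. Otherwise $u/2\le s\le\sqrt{12d}$ by (\ref{sbound}). The convex function $\frac1s+\frac sd$ is at most $3/u$ at both ends of this interval, and (ii) gives $\tau(S)+\frac72\ge u/6$.
\end{proof}

\section{The canonical class of a threefold in $\PP^5$}\label{sectionIII}

For threefolds we need an upper bound for $\chi(\calO_X)$. A direct use of Proposition~(\ref{close}) would cost us a further factor $s$, but the additional dimension provides a better estimate for $L^2.H$.

\begin{theorem}\label{threefold}
Let $X\subset\PP^5$ be a smooth threefold of degree $d$, and let $s$ be the least degree of a hypersurface containing it. Then

\noindent{\rm(i)} $\tau(X)\ge\frac{2sd}{3(d+s^2)}-\frac{14}3$,

\noindent{\rm(ii)} $\tau(X)\ge\frac d{8s}-4$ if $64s^3\le d$,

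\noindent{\rm(iii)} $\tau(X)\ge\frac17d^{1/3}-5$.
\end{theorem}

\begin{proof}
If $s=1$, then $\tau(X)=d-5$ and the claims are clear. Let $s\ge2$, and let $V$ be a hypersurface of degree $s$ containing $X$. A general hyperplane cuts $X$ in a smooth non-degenerate surface $S$, and $V$ in an integral hypersurface which is not singular along $S$. Moreover $L$ restricts to $K_S+3H$. So Proposition~(\ref{genus}), Lemma~(\ref{points}) and formulae (\ref{dp}) and (\ref{ratio}) apply, with the same $d$, $s$ and $\lambda$. We keep the notation of section~\ref{sectionII}.

\step{1} $(d-1)\lambda d/s\le L^2.H\le\lambda^2d$.

The second inequality is the Hodge index theorem on $S$. For the first take a general, hence smooth, surface $W\in|L|$. The map $N(-1)\to\calO_X(s-1)$ defined by $V$ is non-zero on each component of $W$. By Lemma~(\ref{rank2}) and (\ref{c2}),
$$
(d-1)L.H^2-L^2.H\le(s-1)L^2.H .
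$$

\step{2} Proof of (i).

Siu's criterion \cite[Theorem 2.2.15]{L2} says that for nef classes $\alpha,\beta$ on a threefold, $\alpha-\beta$ is big if $\alpha^3>3\alpha^2.\beta$. Hence
\begin{equation}\label{siu}
\tau(X)+4\ge\frac{L^3}{3L^2.H}.
\end{equation}
By (\ref{c2}) and (\ref{pos}) we have $L^3\ge2(d-1)\lambda d-2L^2.H$. With Step 1 this gives $\tau(X)+4\ge\frac23\big(\frac{d-1}\lambda-1\big)$, and (i) follows from (\ref{ratio}).

\medskip
In the next two steps we assume $64s^3\le d$.

\step{3} $\chi(\calO_X)\le\frac{13}8d^3-\frac{d^4}{24s^3}$.

Step 1 and Proposition~(\ref{genus}) give $L^2.H\ge(d-1)^2d/s^2\ge d^3/s^2-d^2/2$. Since $\lambda\le d/2$, formula (\ref{dp}) now shows
\begin{equation}\label{chiS}
\chi(\calO_S)-1\ge\frac{d^3}{6s^2}-\frac{d^2}2 .
\end{equation}
Set $f(k)=h^0(\calO_S(k))-\chi(\calO_S(k))$. The restriction sequences for $C\subset S$ and $S\subset X$ give, for $k\ge1$ and $m\gg0$,
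$$
f(k)\le1-\chi(\calO_S)+\sum_{j=1}^kh^1(\calO_C(j)),\qquad
\chi(\calO_X)\le1+\sum_{k=1}^mf(k).
$$
Those for $\Gamma\subset C$ give $h^1(\calO_C(j))\le\sum_{i>j}(d-h_\Gamma(i))$. By Lemma~(\ref{points}), (\ref{sumw}), (\ref{sume}) and (\ref{chiS}) we obtain
$$
f(k)\le1-\chi(\calO_S)+\sum_i\min(k,i-1)(w_i+\varepsilon_i)\le\frac32d^2-\sum_{i>k+1}(i-1-k)w_i .
$$
The ideal sheaf of a smooth non-degenerate surface of degree $d$ in $\PP^4$ is $(d-1)$-regular \cite{L1}. Hence $f(k)=0$ for $k\ge d-2$. Summing over $1\le k\le d-3$ we find
$$
\chi(\calO_X)\le\frac32d^3-\sum_i\binom{i-1}2w_i .
$$
Finally
$$
\sum_i\binom{i-1}2w_i\ge\int_3^a\frac{(x-3)^2}2(d-sx)\,dx=\frac{s(a-3)^4}{24}\ge\frac{d^4}{24s^3}-\frac{d^3}{2s^2},
$$
and the claim follows since $s\ge2$.

\step{4} Proof of (ii).

The normal bundle sequence gives $c_2(X)=(15-d)H^2+6H.K+K^2$. Inserting this into $24\chi(\calO_X)=-K.c_2(X)$ and substituting $K=L-4H$ we get
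$$
L^3=-24\chi(\calO_X)+6L^2.H+d\big((d-15)(\lambda-4)-32\big).
$$
The last two terms are positive, as $d\ge512$ and $\lambda\ge(d-1)/s>6$. Since $a\ge64s^2$, Step 3 yields
$$
L^3\ge d\,(a^3-39s^2a^2)\ge\tfrac{25}{64}a^3d .
$$
Moreover $\lambda\le a+s\le\frac{129}{128}a$. So (\ref{siu}) and Step 1 give $\tau(X)+4\ge a/8$.

\step{5} Proof of (iii).

Put $u=d^{1/3}$. Since $\tau(X)\ge-4$ we may assume $u\ge2$. If $s\le u/4$, then (ii) gives $\tau(X)+4\ge u^2/2$. Otherwise $u/4\le s\le\sqrt{20d}$ by (\ref{sbound}). On this interval $\frac1s+\frac sd\le\frac9{2u}$ by convexity, and (i) gives $\tau(X)+\frac{14}3\ge\frac4{27}u\ge u/7$.
\end{proof}

\begin{remark}\label{higher}
For $n\ge4$ the situation is much simpler. The Picard group of $X$ is generated by $H$ \cite{La}, so $L=\lambda H$. By (\ref{c2}) and (\ref{pos}) we have $\lambda^2\ge d-1-\lambda$. Hence $\lambda\ge\sqrt d-1$ and $\tau(X)\ge\sqrt d-n-2$.
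\end{remark}

\section{Moving curves and pencils}\label{sectionIV}

By a {\em covering family} on $X$ we mean a smooth projective family of irreducible curves $\mathcal C\to T$ with a dominant morphism $\mathcal C\to X$ which maps the general fibre birationally onto its image. The following comparison is standard.

\begin{lemma}\label{moving}
Suppose that the general curve of a covering family on $X$ has genus $p$, gonality $g$ and degree $\delta$. Then $2p-2\ge\tau(X)\,\delta$ and $g>\frac12\tau(X)+1$.
\end{lemma}

\begin{proof}
After cutting down and shrinking $T$ we may assume that $\mathcal C$ is smooth and generically finite over $X$. Let $F$ be a general fibre. It has trivial normal bundle and is not contained in the ramification divisor, so $2p-2\ge K.F$. For rational $t<\tau(X)$ a multiple of $K-tH$ is effective, and therefore $K.F\ge t\delta$. This proves the first claim.

Let $\varphi:F\to\PP^1$ have degree $g$. A general quotient $\psi$ of two linear forms has degree $\delta$ on $F$ and separates the points of a general fibre of $\varphi$. So $(\varphi,\psi)$ maps $F$ birationally to a curve in $\PP^1\times\PP^1$, and $p\le(g-1)(\delta-1)$. Hence $\tau(X)\delta<2(g-1)\delta$.
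\end{proof}

\begin{proof}[Proof of Theorem~(\ref{main}) and Corollary~(\ref{cormain})]
The bound for $\tau(X)$ is contained in Theorems~(\ref{surface}) and (\ref{threefold}) and Remark~(\ref{higher}). The bound for $\cg(X)$ follows from Lemma~(\ref{moving}). If $X\dashrightarrow\PP^n$ has degree $k$, then the preimages of lines cover $X$ by curves of gonality $\le k$, so $\irr(X)\ge\cg(X)$. The corollary follows, since smooth subvarieties of $\PP^4$ of bounded degree form finitely many families.
\end{proof}

For linear systems on surfaces we can say much more about the degree.

\begin{theorem}\label{pencil}
Let $S\subset\PP^4$ be a smooth surface of degree $d$, and let $A$ be a divisor with $h^0(\calO_S(A))\ge2$. Then
$$
H.A\ge\tfrac12d-2d^{2/3}.
$$
\end{theorem}

The factor $\frac12$ cannot be improved. Indeed, a general hypersurface of degree $m$ cuts a quadric of rank $4$ in a smooth surface of degree $2m$, and this surface has a pencil of plane curves of degree $m$.

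The proof rests on the following inequality. Geometrically, it counts the secant lines through a general point of $\PP^4$ which join two points of the same member of a pencil.

\begin{lemma}\label{secant}
If $h^0(\calO_S(A))\ge2$, then $\big((d-4)H-K\big).(2A-H)\ge0$.
\end{lemma}

\begin{proof}
Let $\Sigma$ be the blow-up of $S\times S$ along the diagonal, with exceptional divisor $q:E\to S$. Subscripts will denote pull-back from the two factors. A point of $\Sigma$ determines a subscheme $\xi\subset S$ of length $2$. The spaces $H^0(\calO_\xi(H))$ form a bundle $\mathcal H$ on $\Sigma$, which is generated by the linear forms and fits into an exact sequence
$$
0\longrightarrow\calO_\Sigma(H_2-E)\longrightarrow\mathcal H\longrightarrow\calO_\Sigma(H_1)\longrightarrow0 .
$$
By (\ref{pos}) the class
$$
\gamma=c_1(\mathcal H)^3-2c_1(\mathcal H)c_2(\mathcal H)=\sum_{i=0}^3H_1^i(H_2-E)^{3-i}
$$
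has non-negative degree on effective divisors. If $\sigma,\sigma'$ are independent sections of $\calO_S(A)$, then $\sigma(x)\sigma'(y)-\sigma'(x)\sigma(y)$ is non-zero and vanishes on the diagonal. Hence $\gamma.(A_1+A_2-E)\ge0$.

For $\zeta=-E|_E$ we have $q_*\zeta=1$, $q_*\zeta^2=K$ and $q_*\zeta^3=K^2-c_2(S)$. Using this and the symmetry of $\mathcal H$ in the two factors we compute
\begin{align*}
\gamma.A_2=\gamma.A_1&=(-3H.A-K.A)+(d-1)H.A=\big((d-4)H-K\big).A,\\
\gamma.E&=6d+4H.K+K^2-c_2(S)=\big((d-4)H-K\big).H .
\end{align*}
The last equality holds because $d^2=c_2(N)=10d+5H.K+K^2-c_2(S)$.
\end{proof}

\begin{proof}[Proof of Theorem~(\ref{pencil})]
Removing the fixed part lowers the degree, so we may assume that $A$ is nef. Put $b=d-2H.A$ and $u=d^{1/3}$. We have to show $b\le4u^2$, and may assume $b>0$. Let $s$ be the least degree of a hypersurface containing $S$.

If $s=1$, then $|A|$ restricts to a pencil on a smooth plane curve of degree $d$, and $H.A\ge d-1$ by Noether's theorem. Let $s\ge2$. Lemma~(\ref{secant}) reads
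\begin{equation}\label{b}
(d-1)b\le L.(H-2A).
\end{equation}

\noindent $s\ge u/3$: Since $L.A\ge0$ we get $(d-1)b\le\lambda d$. Now $\lambda\le d-1$ by (\ref{c2}) and (\ref{pos}), and so $b\le\lambda+1\le\frac ds+s$. By convexity this is at most $4u^2$ for $u/3\le s\le\sqrt{12d}$.

\medskip
\noindent $2\le s\le u/3$: Here $d\ge216$ and $\lambda\le d/2$. By (\ref{hodge}) we have $\|H-2A\|=2\|A\|\le\sqrt d$. So (\ref{hodge}), (\ref{b}) and Proposition~(\ref{close}) give
$$
\Big(\frac d2-1\Big)b\le(d-1-\lambda)b\le\|L\|\,\|H-2A\|\le d\sqrt{7sd}\le\sqrt{7/3}\;d\,u^2 ,
$$
and again $b\le4u^2$.
\end{proof}

\begin{cor}
{\rm(i)} A plane curve on a smooth non-degenerate surface of degree $d$ in $\PP^4$ has degree at most $\frac12d+2d^{2/3}$.

\noindent{\rm(ii)} If the general member of a linear pencil on a smooth surface of degree $d$ in $\PP^4$ is irreducible, then its geometric genus is at least $(\frac1{28}-o(1))\,d^{4/3}$ for $d\to\infty$.
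\end{cor}

\begin{proof}
For (i) apply Theorem~(\ref{pencil}) to the pencil residual to the curve. For (ii) combine it with Theorem~(\ref{surface})(iv) and Lemma~(\ref{moving}).
\end{proof}

The least genus occurring in (ii) is the birational invariant which Ein and Lazarsfeld \cite{EL} call the Konno invariant.

\section{Surfaces on non-normal hypersurfaces}\label{sectionV}

Every integral surface in $\PP^3$ contains smooth curves of arbitrarily high degree \cite{EF}. The following theorem shows that in $\PP^4$ the corresponding statement fails as soon as the hypersurface is singular along a surface.

\begin{theorem}\label{nonnormal}
Let $V\subset\PP^4$ be an integral hypersurface of degree $s$ which is not normal. Then every smooth surface $S\subset V$ has degree $d\le12s^7$.
\end{theorem}

\begin{proof}
We have $s\ge2$. Assume $d>12s^7$. By B\'ezout's theorem $S$ lies on no hypersurface of smaller degree, so the results of section~\ref{sectionII} apply to $V$. We shall estimate the degree of the divisor $D\subset S$ defined by the Jacobian ideal $J$ from both sides.

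\medskip
\noindent{\bf Claim 1 } $H.D\ge\frac ds-s^2\sqrt d$.

\medskip
Let $D_Y$ be the divisorial part of the subscheme of $\tilde Y$ defined by $J$. Since $V$ is not normal, its singular locus has dimension $2$. So the zero set of $J$ meets $Y$ in a curve, and $H.D_Y\ge1$. The system of partial derivatives shows that $(s-1)H-D_Y$ is nef, whence $\|D_Y\|\le(s-1)\sqrt s$ by (\ref{hodge}).

As $C$ is a general hyperplane section, $J\calO_C$ has colength $H.D$. Since $\tilde C\cong C$, this gives $H.D\ge\tilde C.D_Y$. By (\ref{hodge}) and Proposition~(\ref{genus}),
$$
\tilde C.D_Y\ge\frac ds\,H.D_Y-\|\tilde C\|\,\|D_Y\|\ge\frac ds-(s-1)^2\sqrt d .
$$

\noindent{\bf Claim 2 } $H.D\le\frac d{d-1}\big(s^3+\sqrt7\,s^{5/2}\sqrt d\,\big)$.

\medskip
The class $(s-1)H-D$ is nef by Lemma~(\ref{rank2}), so $\|D\|\le s\sqrt d$. By (\ref{hodge}) and Propositions~(\ref{genus}) and (\ref{close}),
$$
\frac{d-1}s\,H.D\le\lambda\,H.D\le L.D+\|L\|\,\|D\|\le s^2d+\sqrt7\,(sd)^{3/2}.
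$$

\noindent{\em End of proof }
Combine the two claims and divide by $s^{5/2}\sqrt d$. Since $s\ge2$ and $d>12s^7$, we obtain
$$
\sqrt{12}<\frac{\sqrt d}{s^{7/2}}\le\frac1{\sqrt s}+\frac d{d-1}\Big(\sqrt{\frac sd}+\sqrt7\Big)<3.4,
$$
a contradiction.
\end{proof}

\section{Outlook}\label{sectionVI}

Theorem~(\ref{surface}) determines the order of $\tau(S)$ at both ends of the range of $s$. If $s=o(d^{1/3})$, then $\tau(S)=(1+o(1))\,d/s$. If $s\ge\epsilon\sqrt d$ for a fixed $\epsilon>0$, then $\tau(S)$ has order $\sqrt d$. In both cases the surface behaves like a complete intersection. One may expect that $\tau(S)$ always has order $d/s$. This would replace the exponent $\frac13$ by $\frac12$, and complete intersections of two hypersurfaces of equal degree show that no larger exponent is possible for $\tau$.

We have not been able to prove this. The loss occurs in Proposition~(\ref{close}), where an error of size $sd$ is summed up to Castelnuovo's bound $d-2$, whereas the main term is concentrated in degrees below $d/s$. To do better one has to control the curves on $S$ whose canonical degree is very large compared to their degree.

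For the irrationality the gap is wider. Projection from a line gives $\irr(S)\le d$, and we know of no obstruction to a lower bound which is linear in $d$. That would be the full analogue of Noether's theorem on plane curves. Theorem~(\ref{pencil}) is a linear bound of this kind, but it concerns the degree of the moving curves rather than their gonality, and it applies only to curves which move in a linear system.

\end{document}
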